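\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\at}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\Res}{Res}

\title{Sorting Real Roots Without Finding Them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study exact computation with the real roots of univariate polynomials that have arbitrary real coefficients. The roots can be \emph{counted} in near-linear time. But for \emph{sorting} them, or for finding the signs of another polynomial at all of them, the known algorithms either take at least quadratic time or depend on how close the roots are.

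We give algorithms that are almost linear in the degree and depend on nothing else. The main step is a change of variable that moves all real roots next to distinct small integers, and that is computed without approximating any root. On the real RAM with square roots we obtain, for every fixed $\eps>0$:
\begin{itemize}
\item \emph{Root sorting:} The real roots of polynomials of total degree $n$ can be sorted, with all ties and multiplicities, in Las Vegas time $O(n^{1+\eps})$.
\item \emph{One-variable formulas:} Satisfiability of a size-$n$ Boolean combination of univariate polynomial inequalities can be decided in Las Vegas time $O(n^{1+\eps})$.
\item \emph{Sign determination:} The sign vectors of $s$ polynomials at the real roots of another one, all of degree at most $d$, can be computed in deterministic time $O(sd^{1+\eps})$. The previous bound, which needs no square roots, is $O(sd^2\log^3 d)$ [Perrucci; TCS'11].
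\end{itemize}
All three exponents are optimal up to $\eps$.
\end{abstract}

\section{Introduction}\label{sec:intro}
Many exact algorithms in computational geometry and real algebra end in the same one-dimensional task: given some univariate polynomials, say in which order their real roots lie on the line. This task orders the events of a sweep over algebraic curves, it is the base case of cylindrical decomposition, and it decides the theory of the reals in one variable. For linear polynomials it is ordinary sorting. We ask whether higher degrees make it harder:
\begin{center}
\emph{Can the real roots of polynomials be sorted almost as fast as real numbers?}
\end{center}
As for sorting, we want a bound on the number of operations that holds for all real inputs.

\paragraph{Background: Sign Determination}
The classical approach goes back to Sturm and Tarski~\cite{Tarski51}. A \emph{Tarski query} asks for the sum of the signs of a polynomial $Q$ over the real roots of a polynomial $P$, and it can be answered in near-linear time~\cite{LickteigR01}. Ben-Or, Kozen and Reif~\cite{BenOrKR86} showed that polynomially many queries solve the \emph{sign determination} problem, which asks for the sign vectors of $Q_1,\dots,Q_s$ at the real roots of $P$. Their method was refined by Roy and Szpirglas~\cite{RoyS90}, Canny~\cite{Canny93}, and Basu, Pollack and Roy~\cite[Chapter~10]{BasuPR06}. For degree $d$, Perrucci~\cite{Perrucci11} reached $O(sd^2\log^3d)$ operations.

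Coste and Roy~\cite{CosteR88} observed that the signs of all derivatives of $P$ at a root, its \emph{Thom encoding}, identify the root and determine its rank. Together these results sort the roots of polynomials of total degree $n$ in time $\tO(n^3)$. We are not aware of any subquadratic bound in terms of $n$ alone, even for two polynomials.

\paragraph{Limits of the Standard Techniques}
There are three natural ways to attack the question, and each meets an obstacle.
\begin{enumerate}
\item \emph{Tarski queries.} The answer to a query has $O(\log n)$ bits, while the interleaving of the roots of two polynomials can carry $\Omega(n)$ bits. So $\Omega(n/\log n)$ queries are needed, and answering them one at a time takes nearly quadratic time.
\item \emph{Numerical approximation.} All roots in the unit disk can be approximated to $b$ bits with $\tO(n\log b)$ operations~\cite{Pan02}; see also~\cite{SagraloffM16}. But the precision needed to tell the roots apart is not bounded in terms of $n$, and the cost of approximation must grow with the precision~\cite{Renegar87}.
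\item \emph{Isolating intervals.} One might hope to compute only numbers that separate the roots. This is impossible in bounded time, even with square roots. Run a deterministic algorithm for a bounded number of steps on $X^3-t$ and $X^3-2t$. For all small $t>0$ it follows one path, and every number it computes is a Puiseux series in $t$ whose exponents have power-of-two denominators. A number between the two real roots would have leading exponent $1/3$.
\end{enumerate}

\subsection{Our Results}
We answer the question affirmatively. Let $f_1,\dots,f_s\in\R[X]$ be nonconstant, and let $\xi_1<\dots<\xi_m$ be the distinct real roots of their product. The \emph{root pattern} of $f_1,\dots,f_s$ consists of the number $m$ and, for each $f_j$, the list of indices $i$ with $f_j(\xi_i)=0$ together with the multiplicities. Throughout, $\eps>0$ is an arbitrary constant and polynomials are given by their coefficient lists.

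\begin{restatable}[Root Sorting]{theorem}{thmsorting}\label{thm:sorting}
The root pattern of nonconstant polynomials $f_1,\dots,f_s\in\R[X]$ of total degree $n$ can be computed in Las Vegas time $O(n^{1+\eps})$.
\end{restatable}

The main tool is a substitute for isolating intervals. Although we cannot separate the real roots of a polynomial where they are, we can compute a polynomial that maps them close to distinct small integers. These integers serve as names for the roots, and we can find the signs of any other polynomial at all named roots at once. We describe three applications.

\paragraph{Application 1: The Theory of the Reals in One Variable}
Consider a Boolean formula $\Phi(x)$ whose atoms have the form $f(x)>0$ or $f(x)=0$ with $f\in\R[X]$. Its \emph{size} is the number of connectives plus the total length of the coefficient lists of its atoms. This includes systems of univariate inequalities, the problem at the core of~\cite{BenOrKR86}.

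\begin{restatable}[One-Variable Formulas]{theorem}{thmformulas}\label{thm:formulas}
Given a formula $\Phi$ of size $n$, we can decide whether some $x\in\R$ satisfies $\Phi(x)$ in Las Vegas time $O(n^{1+\eps})$.
\end{restatable}

\paragraph{Application 2: Sign Determination}
Sign determination is also the last step of many multivariate algorithms, which describe a finite set of sample points by the roots of one univariate polynomial~\cite{Canny93,BasuPR06}. We solve it in time almost linear in the input size.

\begin{restatable}[Sign Determination]{theorem}{thmsigns}\label{thm:signs}
Let $P,Q_1,\dots,Q_s\in\R[X]$ have degree at most $d$, with $P\neq0$ and $s\geq1$. In deterministic time $O(sd^{1+\eps})$ we can list, in some order, the vector $(\sgn Q_1(\alpha),\dots,\sgn Q_s(\alpha))$ for each distinct real root $\alpha$ of $P$.
\end{restatable}

\paragraph{Application 3: Thom Encodings}
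Thom encodings are a standard exact representation of real algebraic numbers~\cite{CosteR88,CuckerLMPR92}. Taking the $Q_j$ to be the derivatives of $P$ improves their cost from $\tO(d^3)$ to almost the worst-case output size.

\begin{corollary}[Thom Encodings]
The Thom encodings of all real roots of a degree-$d$ polynomial can be computed in deterministic time $O(d^{2+\eps})$.
\end{corollary}

\subsection{The Model and its Limitations}
We count the operations $+,-,\cdot,/,\sqrt{\phantom{x}}$ and comparisons on real numbers, and we use no rounding. These are the operations of Ben-Or's algebraic computation trees~\cite{BenOr83}, whose $\Omega(n\log n)$ lower bound for element distinctness applies to Theorem~\ref{thm:sorting}. Two limitations should be kept in mind.
\begin{itemize}
\item The algorithms based on Tarski queries need no square roots, and ours do. We use them only in Lemma~\ref{lem:balance}, but our approach cannot avoid them. For $P=X^2-t$, a polynomial $a+bX$ with $a,b$ rational in $t$ maps the two roots to points at distance $2|b|\sqrt t$, which tends to $0$ or $\infty$ as $t\to0$. We leave open whether our bounds hold with field operations alone.
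\item The algorithms rely on exact arithmetic. We claim no improvement in bit complexity, and for integer coefficients of polynomial length the numerical methods above already use a near-linear number of arithmetic operations. What is new is that the bounds hold for all real inputs.
\end{itemize}

\subsection{Technical Overview}\label{sec:overview}
Let $P$ be squarefree of degree $n$. We think of a polynomial $u$ modulo $P$ as the vector of its values at the $n$ complex roots of $P$. We cannot read this vector, but we can add and multiply such vectors entrywise. We can also apply a polynomial of degree $n$ to all entries, which is \emph{modular composition}. And from the power sums of the entries we can obtain the \emph{characteristic polynomial} $\chi_u$, whose roots are the entries. Our algorithms use a polylogarithmic number of these operations.

\paragraph{Step 1: Approximate Signs}
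Given $w$, we first want a polynomial whose value at each real root is close to the sign of $w$. The usual iterations for the sign function do this quickly if the nonzero values of $w$ have comparable magnitudes, but here they may lie on $n$ arbitrarily distant scales. These scales are visible in the Newton polygon of $\chi_w$. From it we build an even polynomial and an odd polynomial, both with nonnegative coefficients, that have about the same size on every scale that occurs. Their quotient preserves signs and brings all magnitudes into a polynomial range.

\paragraph{Step 2: Names for the Roots}
The derivative of a squarefree polynomial alternates in sign along its real roots. So the sign of $P'$ splits the real roots evenly, however close they are. By Step~1 we can move the two halves next to $0$ and $1$. In this new coordinate each half is a consecutive run of roots, so the derivative of the new characteristic polynomial splits both halves evenly at once. After $\lceil\log n\rceil$ rounds every real root lies next to its own integer.

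To read the signs of some $w$, we shift each root slightly to the left or right according to the approximate sign of $w$. One multipoint evaluation of the characteristic polynomial shows where all the roots went.

\paragraph{Step 3: From Names to Ranks}
The names do not reveal the order of the roots. To find it we run quicksort on many blocks of roots in parallel. A polynomial with exactly one root in a block acts as a pivot for that block, because its signs distinguish the two sides. The difficulty is that we cannot factor $P$ to obtain such polynomials.

We use a variant of Rolle's theorem: there are two polynomials of \emph{half} the degree of $P$ whose roots together separate the real roots of $P$. Applying this recursively gives a tree of polynomials, which we sort from the leaves up. Once a level is sorted, each polynomial of the next level has at most one root per block. A random product of these polynomials then supplies a good pivot to any given block with probability $\Omega(1/\log n)$.

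\paragraph{The Cost of Composition}
Steps 1--3 are a reduction. If modular composition and characteristic polynomials take time $O(n^\kappa)$, then root sorting takes time $\tO(n^\kappa)$. The baby-step giant-step algorithms of Brent and Kung~\cite{BrentK78} and Shoup~\cite{Shoup99} give $\kappa<1.69$, which already makes our algorithms subquadratic in the degree. For composition, Neiger, Salvy, Schost and Villard reach exponent $1.43$~\cite{NeigerSSV24}; see also~\cite{NeigerSSV26}. The almost-linear algorithm of Kedlaya and Umans~\cite{KedlayaU11} works over finite rings and does not apply to real inputs. Appendix~\ref{sec:composition} therefore gives a self-contained proof that every $\kappa>1$ is possible over $\R$.

\paragraph{Related Techniques}
Estimating the moduli of roots by the Newton polygon is classical~\cite{Ostrowski40}. The iteration in Step~1 is the Newton--Schulz iteration~\cite{Higham08}, and Cardinal~\cite{Cardinal96} used sign iterations modulo $P$ for numerical root finding. For polynomials with only real roots, Ben-Or and Tiwari~\cite{BenOrT90} obtained interlacing polynomials of half the degree from the remainder sequence. Isolating an element by sampling at geometric rates goes back to Valiant and Vazirani~\cite{ValiantV86}. Fischer~\cite{Fischer25} combined such sampling with power sums to separate the elements of a real sumset without root finding.

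\section{Preliminaries}\label{sec:prelim}
Let $[n]=\{0,\dots,n-1\}$. Logarithms are binary and $\tO$ hides polylogarithmic factors. For $P\in\R[X]$, let $Z(P)$ be the set of its \emph{real} roots. Squarefree parts are taken to be monic. For monic $P$ with complex roots $\alpha_1,\dots,\alpha_n$ and for $u\in\R[X]$, we write
\[
\chi_u(Y)=\prod_{i=1}^n\bigl(Y-u(\alpha_i)\bigr)\in\R[Y].
\]

\paragraph{Machine Model}
We use the real RAM with square roots~\cite{EricksonHM20}. It has real registers with the operations listed above, and integer registers of $O(\log n)$ bits. Integers can be converted to reals, but not conversely.

\paragraph{Randomization}
Our Las Vegas algorithms are always correct. Their time bounds hold in expectation, and with probability $1-n^{-c}$ for any chosen constant $c$.

\paragraph{Polynomial Arithmetic}
The following tasks take deterministic time $\tO(n)$ on inputs of total degree $O(n)$; see~\cite{GathenG13}: products, division with remainder, gcds, modular inverses, resultants, squarefree decomposition, evaluation and interpolation at $O(n)$ points, and reducing one polynomial modulo several others. The same holds for \emph{rational reconstruction}: given $P$ of degree $n$, a polynomial $w$ and $1\leq k\leq n$, find $b\neq0$ and $r$ with
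\[
r\equiv bw\pmod P,\qquad \deg r<k,\qquad \deg b\leq n-k.
\]
We need one more tool, which is proved in Appendix~\ref{sec:composition}.

\begin{restatable}[Composition]{lemma}{lemcomposition}\label{lem:composition}
Let $\kappa>1$ be a constant. Given a monic $P\in\R[X]$ of degree $n$ and real polynomials $u,\varphi$ of degree at most $n$, we can compute $\varphi(u)\bmod P$ and $\chi_u$ in deterministic time $O(n^\kappa)$.
\end{restatable}

We fix $\kappa=1+\eps/2$, so that any bound $\tO(n^\kappa)$ is $O(n^{1+\eps})$.

\section{Sign Determination in Almost-Linear Time}\label{sec:signs}
In this section $P$ is monic and squarefree of degree $n\geq1$, and all algorithms are deterministic. We approximate signs in Section~\ref{sec:approx}, name the roots in Section~\ref{sec:label}, and read off exact signs in Section~\ref{sec:read}.

\subsection{Approximate Signs}\label{sec:approx}
The first lemma removes the dependence on magnitudes.

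\begin{lemma}[Balancing]\label{lem:balance}
Let $\chi\in\R[Y]$ be nonzero of degree at most $n$, and let $K=n(2n+1)$. In time $\tO(n)$ we can compute $E_0,E_1\in\R[Y]$ of degree at most $n$ such that $E_0>0$ on $\R$, $E_1(0)=0$, and every nonzero real root $y$ of $\chi$ satisfies
\[
\sgn E_1(y)=\sgn y\qquad\text{and}\qquad \frac1K\leq\frac{|E_1(y)|}{E_0(y)}\leq K.
\]
\end{lemma}
\begin{proof}
Divide $\chi$ by a power of $Y$ so that $\chi(0)\neq0$. Let $a_k$ be the absolute value of the coefficient of $Y^k$, and let $S=\{k:a_k\neq0\}$. Call $k\in S$ a \emph{vertex} if $(k,\log a_k)$ is a vertex of the upper convex hull of $\{(i,\log a_i):i\in S\}$. We can find the vertices without taking logarithms. A hull scan makes $O(n)$ orientation tests, and the test for $i<j<k$ compares $a_j^{k-i}$ with $a_i^{k-j}a_k^{j-i}$, which takes $O(\log n)$ multiplications.

Call a pair $k<l$ in $S$ \emph{close} if $k$ or $l$ is a vertex and no vertex lies strictly between them. If $k$ is a vertex then the pair is determined by $l$, and symmetrically, so there are at most $2n$ close pairs. For each of them write $l-k=2^eq$ with $q$ odd, and compute $b=a_k(a_l/a_k)^{1/2^e}$ with $e$ square roots. Associate with the pair the two monomials
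\[
a_kY^k\qquad\text{and}\qquad bY^{k+q}.
\]
One has even degree and the other has odd degree. Let $E_0$ be $a_0$ plus the sum of the even monomials of all close pairs, and let $E_1$ be the sum of the odd ones. Then $E_0>0$ on $\R$ and $E_1(0)=0$.

Let $y\neq0$ be a real root of $\chi$. Put $T_k=a_k|y|^k$ and $M=\max_kT_k$. Since
\[
b|y|^{k+q}=T_k^{1-1/2^e}\,T_l^{1/2^e},
\]
both monomials of a close pair $k<l$ have absolute value between $T_k$ and $T_l$ at $y$. Hence $E_0(y)$ and $|E_1(y)|$ are at most $(2n+1)M$. All terms of $E_0(y)$ are positive, and all terms of $E_1(y)$ have the sign of $y$. It therefore suffices to find one close pair whose two values $T$ are both at least $M/n$.

The quantity $\log T_k=\log a_k+k\log|y|$ is maximized at a vertex, so $T_k=M$ for some vertex $k$. Since $\chi(y)=0$, there is some $l\neq k$ with $T_l\geq M/n$. If no vertex lies strictly between $k$ and $l$, then these two indices form a close pair. Otherwise let $k'$ be the vertex next to $k$ on the side of $l$. The point $(k',\log a_{k'})$ lies on or above the segment joining the points of $k$ and $l$. Thus $T_{k'}\geq\min(T_k,T_l)\geq M/n$, and $k,k'$ form a close pair.
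\end{proof}

\begin{lemma}[Approximate Sign]\label{lem:approx}
Given $w$ of degree less than $n$ and $0<\delta<1$, we can compute in time $\tO(n^\kappa+n\log(1/\delta))$ a polynomial $\sigma$ of degree less than $n$ such that $|\sigma(\alpha)-\sgn w(\alpha)|\leq\delta$ for all $\alpha\in Z(P)$.
\end{lemma}
\begin{proof}
Compute $\chi_w$, apply Lemma~\ref{lem:balance} to it, and compute $e_i=E_i(w)\bmod P$ for $i=0,1$. The polynomial $e_0$ may vanish at non-real roots of $P$, so let $P_1=P/\gcd(P,e_0)$. Since $e_0$ is positive on $Z(P)$, we have $Z(P_1)=Z(P)$. If $P_1=1$ we return $0$. Otherwise $e_0$ is invertible modulo $P_1$, because $P$ is squarefree, and we compute
\[
z=e_1/(Ke_0)\bmod P_1.
\]
Let $\alpha\in Z(P)$. If $w(\alpha)=0$ then $z(\alpha)=0$. Otherwise $w(\alpha)$ is a nonzero real root of $\chi_w$, so $z(\alpha)$ has the sign of $w(\alpha)$ and $K^{-2}\leq|z(\alpha)|\leq1$.

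Now repeatedly replace $z$ by $\psi(z)\bmod P$, where $\psi(t)=(3t-t^3)/2$. The map $\psi$ is odd and sends $[0,1]$ into itself. For $t\in[0,\frac12]$ we have $\psi(t)\geq\frac{11}8t$, and for $t\in[\frac12,1]$ we have
\[
1-\psi(t)=\tfrac12(1-t)^2(2+t)\leq\tfrac58(1-t).
\]
After $O(\log(K/\delta))$ iterations, each of cost $\tO(n)$, we can take $\sigma=z$.
\end{proof}

\subsection{Naming the Roots}\label{sec:label}

\begin{definition}[Labeling]
Let $L=\lceil\log n\rceil$. A \emph{labeling} of $P$ consists of real polynomials $v_0,\dots,v_{L-1},\lambda$ of degree less than $n$ such that the \emph{labels}
\[
\lab(\alpha)=\sum_{i\in[L]:\ v_i(\alpha)>0}2^i\ \in[2n]
\]
of the roots $\alpha\in Z(P)$ are distinct, and $|\lambda(\alpha)-\lab(\alpha)|\leq\frac1{16}$ for all $\alpha\in Z(P)$.
\end{definition}

To construct a labeling we need to break ties between values.

\begin{lemma}[Perturbation]\label{lem:perturb}
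Given a real polynomial $\lambda$ of degree less than $n$, we can compute in time $\tO(n^\kappa)$ a real polynomial $u$ of degree less than $n$ that is injective on the complex roots of $P$ and differs from $\lambda$ by at most $\frac1{16}$ at each of them.
\end{lemma}
\begin{proof}
Let $\chi$ be the squarefree part of $\chi_\lambda$. Let $\rho$ be one plus the largest absolute value of a coefficient of $P$ or $\chi$. By Cauchy's bound, all complex roots of both have modulus at most $\rho$. Compute
\[
\Delta=|\Res(\chi,\chi')|\,/\,(2\rho)^{n^2}
\]
using repeated squaring. The numerator is the product of the distances between all ordered pairs of distinct roots of $\chi$. There are fewer than $n^2$ such pairs, each at distance at most $2\rho$. So $0<\Delta\leq1$, and distinct roots of $\chi$ are at distance at least $\Delta$.

Let $u=(\lambda+\frac{\Delta}{16\rho}X)\bmod P$. At every root of $P$ it differs from $\lambda$ by at most $\Delta/16$. Consider roots $\alpha\neq\beta$. If $\lambda(\alpha)=\lambda(\beta)$, the added term separates them. Otherwise $|u(\alpha)-u(\beta)|\geq\Delta-\Delta/8>0$.
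\end{proof}

\begin{lemma}[Computing a Labeling]\label{lem:label}
A labeling of $P$ can be computed in time $\tO(n^\kappa)$.
\end{lemma}
\begin{proof}
We construct $v_0,v_1,\dots$ in turn. For each $v_i$ we compute an approximate sign $\sigma_i$ by Lemma~\ref{lem:approx} with $\delta=1/(16n)$. Once $v_0,\dots,v_{j-1}$ are known, define
\[
\lab_j(\alpha)=\sum_{i\in[j]:\ v_i(\alpha)>0}2^i\qquad\text{and}\qquad\lambda_j=\sum_{i\in[j]}2^i\cdot\frac{1+\sigma_i}2.
\]
We maintain that no $v_i$ vanishes on $Z(P)$, and that $\lab_j$ takes each value at most $\lceil n/2^j\rceil$ times on $Z(P)$. This holds for $j=0$. Since $2^L<2n$, the first condition gives
\[
|\lambda_j(\alpha)-\lab_j(\alpha)|\leq2^j\delta/2\leq\tfrac1{16}\qquad\text{for all }\alpha\in Z(P).
\]

For $j<L$, apply Lemma~\ref{lem:perturb} to $\lambda_j$ to obtain $u$, and set
\[
v_j=\chi_u'(u)\bmod P.
\]
As $u$ is injective on the roots of $P$, the polynomial $\chi_u$ is squarefree, so $v_j$ vanishes at no root. If $\alpha$ is a non-real root then $u(\alpha)$ is not real, since otherwise $u(\overline\alpha)=u(\alpha)$. Hence the real roots of $\chi_u$ are exactly the numbers $u(\alpha)$ with $\alpha\in Z(P)$.

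Fix an integer $c$. The roots $\alpha\in Z(P)$ with $\lab_j(\alpha)=c$ are exactly those with $|u(\alpha)-c|\leq\frac18$. Their images are thus consecutive real roots of $\chi_u$, along which $\chi_u'$ alternates in sign. If there are $t$ such roots, then $v_j$ takes each sign on at most $\lceil t/2\rceil$ of them. This proves the invariant for $j+1$.

After $L$ rounds $\lab_L$ is injective, and we set $\lambda=\lambda_L$. Each round takes time $\tO(n^\kappa)$.
\end{proof}

\subsection{Reading Off the Signs}\label{sec:read}

\begin{lemma}[Sign Query]\label{lem:query}
Given a labeling of $P$ and a polynomial $w$ of degree less than $n$, we can compute the set $\{(\lab(\alpha),\sgn w(\alpha)):\alpha\in Z(P)\}$ in time $\tO(n^\kappa)$.
\end{lemma}
\begin{proof}
For $\alpha\in Z(P)$ let $t(\alpha)=6\lab(\alpha)+2\sgn w(\alpha)$. These are distinct even integers between $-2$ and $12n$, and $t(\alpha)$ determines both the label and the sign. So it suffices to find these integers.

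Compute $\sigma$ by Lemma~\ref{lem:approx} with $\delta=\frac1{16}$, and let $\mu=6\lambda+2\sigma$. Then $|\mu(\alpha)-t(\alpha)|\leq\frac12$ on $Z(P)$. From the squarefree decomposition of $\chi_\mu$, compute the monic squarefree polynomial $F$ whose roots are the roots of $\chi_\mu$ of odd multiplicity.

A non-real root of $P$ may have a real value under $\mu$. In that case its conjugate has the same value, so the non-real roots contribute an even multiplicity to every real number. Therefore $Z(F)=\{\mu(\alpha):\alpha\in Z(P)\}$. In particular, $F$ vanishes at no odd integer, and an even integer $t$ has the form $t(\alpha)$ if and only if $F(t-1)F(t+1)<0$. We test this for all $O(n)$ candidates by one multipoint evaluation.
\end{proof}

\thmsigns*
\begin{proof}
We may assume that $P$ is nonconstant, and we replace it by its squarefree part. Compute a labeling by Lemma~\ref{lem:label}, apply Lemma~\ref{lem:query} to each $Q_j\bmod P$, and group the answers by label. This takes time $s\cdot\tO(d^\kappa)$.
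\end{proof}

\section{Root Sorting in Almost-Linear Time}\label{sec:sorting}
We now recover the order of the roots from $O(\log^3n)$ sign queries. Section~\ref{sec:rolle} provides the polynomials that serve as pivots, and Section~\ref{sec:algorithm} gives the algorithm.

\subsection{Rolle's Theorem with Half the Degree}\label{sec:rolle}

\begin{lemma}[Separating Polynomials]\label{lem:rolle}
Let $G\in\R[X]$ be squarefree of degree $d\geq2$. In time $\tO(d)$ we can compute nonzero polynomials $b,r$ of degree at most $d/2$ such that, for any real roots $\alpha<\beta$ of $G$, the product $br$ has a root in $[\alpha,\beta]$.
\end{lemma}
\begin{proof}
Rational reconstruction with $k=\lceil d/2\rceil$ gives $b\neq0$ and $r$ of degree at most $d/2$ with $r\equiv bG'\pmod G$. Since $G'$ is invertible modulo $G$, also $r\neq0$. We may assume that $\alpha$ and $\beta$ are consecutive real roots, so that $G'(\alpha)G'(\beta)<0$. Then
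\[
(br)(\alpha)\cdot(br)(\beta)=b(\alpha)^2\,b(\beta)^2\,G'(\alpha)\,G'(\beta)\leq0,
\]
and the intermediate value theorem applies.
\end{proof}

The \emph{children} of $G$ are the squarefree parts of $b$ and $r$, where constants are discarded. A linear polynomial has no children.

\subsection{The Algorithm}\label{sec:algorithm}

\begin{lemma}[Sorting the Labels]\label{lem:sort}
Let $P$ be monic and squarefree of degree $n\geq1$. In Las Vegas time $\tO(n^\kappa)$ we can compute a monic squarefree multiple $P^*$ of $P$ of degree $\tO(n)$, a labeling of $P^*$, and the labels of the real roots of $P$ listed in increasing order of the roots.
\end{lemma}
\begin{proof}
Let $\mathcal F_0$ be the list consisting of $P$, and let $\mathcal F_{\ell+1}$ be the list of children of the members of $\mathcal F_\ell$. The list $\mathcal F_\ell$ has at most $2^\ell$ members, each of degree at most $n/2^\ell$, and it is empty for $\ell>\log n$. Let $P^*$ be the squarefree part of the product of all members of all lists. All this takes time $\tO(n)$. Compute a labeling of $P^*$ and let $R=Z(P^*)$. The algorithm refers to the elements of $R$ by their labels. By Lemma~\ref{lem:query}, one \emph{query} gives the signs of a polynomial on all of $R$ in time $\tO(n^\kappa)$.

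We maintain a partition of $R$ into a sequence of \emph{blocks}, such that every element of a block is smaller than every element of the later blocks. Initially $R$ is a single block.

\emph{Refining by a polynomial.} Let $H$ be a monic divisor of $P^*$. One query gives its signs on $R$, and in particular the set $Z(H)\subseteq R$. As $H$ is monic and squarefree, its sign at a point $\alpha\notin Z(H)$ is $(-1)^t$, where $t$ is the number of its real roots above $\alpha$. Suppose that a block $B$ contains exactly one root $\gamma$ of $H$. We know how many roots of $H$ lie in later blocks. So for every other $\alpha\in B$, the sign of $H(\alpha)$ tells us whether $\alpha<\gamma$. We replace $B$ by the elements below $\gamma$, the singleton $\{\gamma\}$, and the elements above $\gamma$, omitting empty parts. We do this for all such blocks at once, in $O(|R|)$ additional time.

\emph{Processing a level.} We go through $\ell=\lfloor\log n\rfloor,\dots,0$. The goal of level $\ell$ is to make every real root of a member of $\mathcal F_\ell$ a singleton block. One query with the product of $\mathcal F_\ell$ identifies these roots. Let $J=\lceil\log n\rceil+1$. Until the goal is reached, we repeat the following round:
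\begin{enumerate}
\item Choose $j\in\{1,\dots,J\}$ uniformly at random.
\item Sample each member of $\mathcal F_\ell$ independently with probability $2^{-j}$.
\item Refine by the squarefree part $H$ of the product of the sampled members.
\end{enumerate}
Every refinement is correct, and after level $0$ the real roots of $P$ are singletons. So the output is always correct, and it remains to bound the number of rounds.

During level $\ell$, each $G\in\mathcal F_\ell$ has at most one root in each block. Indeed, suppose that two roots $\alpha<\beta$ of $G$ lie in one block. By Lemma~\ref{lem:rolle}, a child of $G$ has a root $\gamma\in[\alpha,\beta]$. Then $\gamma\in R$, so $\gamma$ lies in the same block. But level $\ell+1$ made $\gamma$ a singleton, a contradiction.

Define the \emph{weight} of a block as the number of members of $\mathcal F_\ell$ that have a root in it.

\begin{claim}\label{clm:progress}
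Let $B$ be a block of weight $W\geq1$. With probability at least $1/(16J)$, a round replaces $B$ by a singleton and at most two further blocks, each of weight at most $3W/4$.
\end{claim}

Assume the claim, and fix a real root $\alpha$ of a member of $\mathcal F_\ell$. The weight of its block lies between $1$ and $n$ and never increases. So $\alpha$ is a singleton once the event of the claim has occurred $O(\log n)$ times for its block. By a Chernoff bound and a union bound over $\alpha$, the level ends after $O(\log^2n)$ rounds with high probability. This holds from any state reached during the level, so it also bounds the expected number of rounds. In total we make $O(\log^3n)$ queries.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:progress}]
Let $G_1,\dots,G_W$ be the members with a root in $B$, ordered so that these roots satisfy $\gamma_1\leq\dots\leq\gamma_W$. With probability $1/J$ we choose $j=\lceil\log(2W)\rceil$, and then $p=2^{-j}$ satisfies $\frac1{4W}<p\leq\frac1{2W}$. Condition on this choice. For each $i$, the probability that $G_i$ is the only one of $G_1,\dots,G_W$ to be sampled is
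\[
p(1-p)^{W-1}\geq p(1-pW)\geq\frac1{8W}.
\]
In this case $B\cap Z(H)=\{\gamma_i\}$, so $B$ is split at $\gamma_i$. The two other parts have weights at most $i-1$ and $W-i$. Both are at most $3W/4$ if $W/4\leq i\leq3W/4+1$, which holds for at least $W/2$ indices $i$. The corresponding events are disjoint, so their total probability is at least $1/16$.
\end{proof}

\thmsorting*
\begin{proof}
Compute the squarefree decomposition of each $f_j$, and let $\mathcal G$ be the list of all nonconstant monic factors that occur. Their total degree is at most $n$. The multiplicity of a root in $f_j$ is given by the factor of $f_j$ that vanishes there. So it suffices to find $m$ and, for each $g\in\mathcal G$, the indices $i$ with $g(\xi_i)=0$.

Apply Lemma~\ref{lem:sort} to the squarefree part of $f_1\cdots f_s$. This gives $m$, a labeling $v_0,\dots,v_{L-1},\lambda$ of $P^*$, and a table that maps the label of $\xi_i$ to $i$. Reduce each $v_k$ modulo all $g\in\mathcal G$, in total time $\tO(n)$. For each $g$, compute a separate labeling of $g$ by Lemma~\ref{lem:label}, and use Lemma~\ref{lem:query} to obtain the sign vector of $v_0,\dots,v_{L-1}$ at each real root of $g$. By definition, this vector determines the label of that root with respect to $P^*$, and the table gives its index. This last step takes time
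\[
(L+1)\sum_{g\in\mathcal G}\tO\bigl((\deg g)^\kappa\bigr)=\tO(n^\kappa).\qedhere
\]
\end{proof}

\appendix

\section{Modular Composition over the Reals}\label{sec:composition}
In this section we prove the tool from Section~\ref{sec:prelim}.

\lemcomposition*

Following Kedlaya and Umans~\cite{KedlayaU11}, we reduce composition to multivariate multipoint evaluation. Throughout this section $m$ is a constant number of variables, and hidden factors may depend on it.

\begin{lemma}[Multipoint Evaluation]\label{lem:multipoint}
Let $D\geq2$ and let $f\in\R[x_1,\dots,x_m]$ have degree less than $D$ in each variable. We can evaluate $f$ at $D^m$ given points of $\R^m$ in deterministic time $\tO(D^{m+4})$.
\end{lemma}

Evaluation on a grid is easy, one variable at a time. We will deform the equations of a grid until some of its points move to the given points, and follow the values of $f$ along the way. Following the solutions of a deformed system as power series is a standard method for solving polynomial equations; see e.g.~\cite{HeintzKPSW00}.

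Let $k=mD$ and $G(X)=\prod_{i\in[k]}(X-i)$. A \emph{deformation} is a system $g=(g_1,\dots,g_m)$ with
\[
g_j=G(x_j)+\tau h_j(\tau,x),
\]
where $h_j$ has degree less than $k$ in $\tau$ and \emph{total} degree less than $k$ in $x=(x_1,\dots,x_m)$. At $\tau=0$ and $x=z\in[k]^m$, the Jacobian $M=(\partial g_j/\partial x_l)_{j,l}$ is the invertible diagonal matrix with entries $G'(z_j)$. By Hensel's lemma there is a unique \emph{branch} $z(\tau)\in\R[[\tau]]^m$ with $z(0)=z$ and $g(\tau,z(\tau))=0$. Moreover, any solution modulo $\tau^r$ with constant term $z$ agrees with this branch modulo $\tau^r$.

For $F\in\R[\tau,x]$ we write $F\at z=F(\tau,z(\tau))$. We call $F$ \emph{reduced} if it has degree at most $k$ in $\tau$ and less than $k$ in each $x_j$. Polynomials in $\tau,x$ of degree $O(k)$ can be multiplied, and divided by $G(x_j)$, in time $\tO(k^{m+1})$.

\begin{lemma}[Reduction]\label{lem:reduce}
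Given a deformation and a polynomial $F\in\R[\tau,x]$ of degree $O(k)$, we can compute in time $\tO(k^{m+2})$ a reduced polynomial $\operatorname{red}(F)$ with $\operatorname{red}(F)\at z\equiv F\at z\pmod{\tau^{k+1}}$ for all $z\in[k]^m$.
\end{lemma}
\begin{proof}
We compute modulo $\tau^{k+1}$. Let $d$ be the total degree of $F$ in $x$. Dividing successively by $G(x_1),\dots,G(x_m)$ gives $F=F_0+\sum_jQ_jG(x_j)$, where $F_0$ is reduced and each $Q_j$ has total degree at most $d-k$ in $x$. Let $F_1=-\sum_jQ_jh_j$. Then $F\at z\equiv F_0\at z+\tau F_1\at z$, and $F_1$ again has total degree at most $d$ in $x$. Repeat the step with $F_1$. After $k+1$ steps the remaining term is a multiple of $\tau^{k+1}$ and can be dropped.
\end{proof}

\begin{lemma}[Following the Branches]\label{lem:follow}
Given a deformation and a reduced polynomial $F$, we can compute $F\at z\bmod\tau^{k+1}$ for all $z\in[k]^m$ in total time $\tO(k^{m+3})$.
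\end{lemma}
\begin{proof}
We first compute a vector $V=(V_1,\dots,V_m)$ of reduced polynomials that gives the velocity of every branch:
\[
V\at z\equiv z'(\tau)\pmod{\tau^{k+1}}\qquad\text{for all }z\in[k]^m.
\]
Differentiating $g\at z=0$ gives $(\partial_\tau g)\at z+M\at z\,z'(\tau)=0$. Let $q$ be the inverse of $G'$ modulo $G$, and let $U$ be the diagonal matrix with entries $q(x_j)$. Then $U\at z\,M\at z\equiv I\pmod\tau$. Starting from $V=0$, iterate
\[
V\gets\operatorname{red}\bigl(V-U(\partial_\tau g+MV)\bigr).
\]
Modulo $\tau^{k+1}$, each iteration multiplies the error $V\at z-z'(\tau)$ by $I-U\at z\,M\at z$, which is divisible by $\tau$. So $k+1$ iterations suffice.

Now let $F^{(0)}=F$, and for $i\in[k]$ let
\[
F^{(i+1)}=\operatorname{red}\Bigl(\partial_\tau F^{(i)}+\sum_{j=1}^mV_j\cdot\partial_{x_j}F^{(i)}\Bigr).
\]
By the chain rule, $F^{(i+1)}\at z\equiv\frac{d}{d\tau}\bigl(F^{(i)}\at z\bigr)\pmod{\tau^{k+1}}$. By induction, $F^{(i)}\at z$ agrees with the $i$-th derivative of $F\at z$ modulo $\tau^{k+1-i}$. Hence for $i\leq k$ the coefficient of $\tau^i$ in $F\at z$ is $F^{(i)}(0,z)/i!$. We obtain these values by evaluating $F^{(i)}(0,x)$ on the grid $[k]^m$, in time $\tO(k^m)$ for each $i$. The cost is dominated by $O(k)$ calls to Lemma~\ref{lem:reduce}.
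\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:multipoint}]
Index the given points as $a_z$ with $z\in[D]^m$, and let $t_z=z+\tau(a_z-z)$. We construct a deformation whose branches satisfy $z(\tau)\equiv t_z\pmod{\tau^{k+1}}$ for all $z\in[D]^m$. The other branches may move arbitrarily.

Start with $h_1=\dots=h_m=0$, for which the congruence holds modulo $\tau$. Suppose that it holds modulo $\tau^r$, where $1\leq r\leq k$. Applying Lemma~\ref{lem:follow} to $x_1,\dots,x_m$, we compute vectors $e_z\in\R^m$ with
\[
z(\tau)\equiv t_z+\tau^re_z\pmod{\tau^{r+1}}.
\]
By interpolation on $[D]^m$, compute polynomials $p_j(x)$ of degree less than $D$ in each variable with $p_j(z)=G'(z_j)\,e_{z,j}$. They have total degree less than $k$, so the polynomials $g_j+\tau^rp_j$ again form a deformation. Taylor expansion around the old branch gives
\[
(g_j+\tau^rp_j)(\tau,t_z)\equiv-\tau^rG'(z_j)\,e_{z,j}+\tau^rp_j(z)\equiv0\pmod{\tau^{r+1}}.
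\]
So the branch of the new deformation agrees with $t_z$ modulo $\tau^{r+1}$.

After $k$ such steps, apply Lemma~\ref{lem:follow} to $f$. This yields $f(t_z)\bmod\tau^{k+1}$ for all $z\in[D]^m$. As $f(t_z)$ has degree less than $k$ in $\tau$, we know it exactly, and its value at $\tau=1$ is $f(a_z)$. We made $O(k)$ calls to Lemma~\ref{lem:follow}, so the total time is $\tO(k^{m+4})=\tO(D^{m+4})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:composition}]
Choose a constant $m$ with $1+5/m<\kappa$, and let $D=\lceil(n+1)^{1/m}\rceil$. Writing the exponents of $\varphi$ in base $D$ gives a polynomial $f$ of degree less than $D$ in each variable with $\varphi(Y)=f(Y,Y^D,\dots,Y^{D^{m-1}})$. Compute $u_j=u^{D^{j-1}}\bmod P$ for $j=1,\dots,m$ by repeated squaring. The polynomial
\[
f(u_1(X),\dots,u_m(X))
\]
is congruent to $\varphi(u)$ modulo $P$ and has degree less than $mDn$. Evaluate the $u_j$ on $[mDn]$, and evaluate $f$ at the resulting points by at most $mD$ calls to Lemma~\ref{lem:multipoint}. Then interpolate and reduce modulo $P$. The time is $\tO(D^{m+5})=\tO(n^{1+5/m})$.

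For $\chi_u$ we use transposition, as in~\cite{Shoup99}. Let $\alpha_1,\dots,\alpha_n$ be the complex roots of $P$. Over $\R$, one can convert between a monic polynomial of degree $n$ and the first $n$ power sums of its roots in time $\tO(n)$~\cite{BostanFSS06}. So from $\varphi(u)\bmod P$ we obtain $\sum_i\varphi(u(\alpha_i))$ as an inner product with the power sums of the $\alpha_i$.

For fixed $P$ and $u$, this whole computation is a linear straight-line program in the coefficients of $\varphi$. Indeed, the deformations and the vectors $V$ do not depend on $\varphi$, no test depends on $\varphi$, and every polynomial product has a factor that does not depend on $\varphi$. We can write this program down in time $O(n^\kappa)$. By the transposition principle~\cite[Chapter~13]{BurgisserCS97}, running a linear program for one linear form backwards yields all coefficients of the form, in time linear in the size of the program. Here the coefficients are the power sums $\sum_iu(\alpha_i)^j$ for $0\leq j\leq n$, from which we recover $\chi_u$.
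\end{proof}

\section{Deciding One-Variable Formulas}\label{sec:formulas}

\thmformulas*
\begin{proof}
Compute the root pattern of the nonconstant polynomials in $\Phi$ by Theorem~\ref{thm:sorting}. The $m$ roots and the open intervals around them divide $\R$ into cells, which we number $0,\dots,2m$ from left to right. The sign of a polynomial $f$ on each cell is determined by its leading coefficient and by the indices and multiplicities of its roots. So for each atom we can list the cells that satisfy it as $O(1+\deg f)$ runs of consecutive cells.

We evaluate $\Phi$ from the atoms up, and we may assume that it uses only negations and binary disjunctions. A \emph{boundary} of a set of cells is an index $i\geq1$ such that exactly one of the cells $i-1,i$ belongs to the set. We store the set of cells satisfying a subformula by a bit for cell $0$ and a balanced search tree of its boundaries. A membership test is then a rank query. Every boundary of a subformula is a boundary of one of its atoms, so a subformula of size $t$ has $O(t)$ boundaries.

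A negation flips the bit. For a disjunction, we add each run of the smaller subformula to the set of the larger one. This deletes the boundaries covered by the run and inserts at most two. Each symbol of $\Phi$ lies in the smaller subformula $O(\log n)$ times, so there are $O(n\log n)$ insertions in total, and no more deletions than insertions. The evaluation thus takes time $O(n\log^2n)$, and $\Phi$ is satisfiable if and only if the final set is nonempty.
\end{proof}

\end{document}
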